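\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[The sharp bound for nonobtuse triangulations]
{The sharp bound for nonobtuse triangulations of PSLGs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every planar straight line graph with $n$ vertices has a
conforming nonobtuse triangulation with $O(n^2 2^{\log^* n})$ elements,
where $\log^*$ is the iterated logarithm, and we construct graphs for
which this many are necessary. The previous bounds were $O(n^{2.5})$, due
to Bishop, and $\Omega(n^2)$. In particular, quadratically many triangles
do not always suffice. The same sharp bound holds for acute and for
Gabriel triangulations, and the upper bound also improves the best known
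estimate for conforming Delaunay triangulations.
\end{abstract}

\maketitle

\section{Introduction}

A {\bf planar straight line graph} (PSLG) $\Gamma$ consists of finitely
many vertices in the plane and of non-crossing segments joining some pairs
of them. A triangulation of a finite point set {\bf conforms} to $\Gamma$
if every vertex of $\Gamma$ is one of its vertices and every edge of
$\Gamma$ is a union of its edges. It is {\bf nonobtuse} if no angle
exceeds $90^\circ$. We ask how many triangles a conforming nonobtuse
triangulation needs, in terms of the number $n$ of vertices of $\Gamma$.
For any smaller angle bound, long thin rectangles show that there is no
estimate in terms of $n$ alone.

The existence of nonobtuse triangulations goes back to Burago and
Zalgaller \cite{BZ} and to Baker, Grosse and Rafferty \cite{BGR}. For
polygons, Bern and Eppstein \cite{BE} obtained $O(n^2)$ triangles, and
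Bern, Mitchell and Ruppert \cite{BMR} obtained $O(n)$. A general PSLG is
harder because the meshes on the two sides of an edge must agree, and
$\Omega(n^2)$ triangles can be required \cite{BE}. The first polynomial
upper bound, $O(n^{2.5})$, was proved by Bishop \cite{Bishop}, who also
obtained $O(n^2)$ for triangulated simple polygons and for each fixed angle
bound larger than $90^\circ$. Later work includes uniform angle bounds
\cite{Bishop2} and practical algorithms \cite{FKKS}, but as far as we know
the gap between $n^2$ and $n^{2.5}$ has not been narrowed.

We close this gap. Let $\log^* n$ be the number of times $\log_2$ must be
applied to $n$ to give a number $\le 1$. The function $2^{\log^* n}$ is
unbounded, but it grows more slowly than any fixed iterate of the
logarithm.

\begin{thm}\label{upper}
Every PSLG with $n$ vertices has a conforming nonobtuse triangulation with
$O(n^2 2^{\log^* n})$ elements.
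\end{thm}

A triangulation is {\bf Gabriel} if each edge is the diameter of an open
disk containing no vertex. Nonobtuse triangulations are Gabriel, and
Gabriel triangulations are Delaunay (see \cite[Section 1]{Bishop}). Hence
the next result shows that Theorem \ref{upper} is sharp.

\begin{thm}\label{lower}
There is a $c>0$ such that for every large $n$ there is a PSLG with at
most $n$ vertices, all of whose conforming Gabriel triangulations have at
least $c\,n^2 2^{\log^* n}$ elements.
\end{thm}

A nonobtuse triangulation with $N$ elements can be converted into an acute
one with $O(N)$ elements \cite{Maehara,Yuan}, and its edges can be covered
by the Voronoi diagram of $O(N)$ points \cite{SDHK}. As in \cite{Bishop},
we therefore get the following.

\begin{cor}
The worst case size of a smallest conforming nonobtuse, acute or Gabriel
triangulation of a PSLG with $n$ vertices is $\Theta(n^2 2^{\log^* n})$.
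\end{cor}

\begin{cor}
Every PSLG with $n$ vertices has a conforming Delaunay triangulation with
$O(n^2 2^{\log^* n})$ elements, and is covered by the Voronoi diagram of
$O(n^2 2^{\log^* n})$ points.
\end{cor}

The earlier Delaunay bounds were $O(n^3)$, by Edelsbrunner and Tan
\cite{ET}, and $O(n^{2.5})$ \cite{Bishop}. Our lower bound uses the
Gabriel condition, and we do not know whether the last corollary is sharp.

The framework for the upper bound is Bishop's. From \cite{Bishop} we take
the reduction to Gabriel edges, the propagation of points along paths
determined by inscribed circles, the greedy choice of tubes that intercept
all long paths, the bending of paths inside tubes, and the use of closed
loops in spirals. In \cite{Bishop} each of $O(n)$ tubes may be cut into
about $\sqrt n$ narrower ones. Our main new estimate, Theorem \ref{count},
shows that tubes with about $n2^{\log^* n}$ steps need only $O(1)$ cuts on
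average.

Section \ref{gabriel} recalls the reduction to Gabriel edges. Theorem
\ref{lower} is proved in Section \ref{example}, which can be read on its
own and explains where $2^{\log^* n}$ comes from. In Sections \ref{tubes}
and \ref{reduction} we state Theorem \ref{count} and deduce Theorem
\ref{upper} from it. Section \ref{overview} outlines the proof of Theorem
\ref{count}, and Sections \ref{arches}--\ref{doubling} carry it out. We
write $X\lesssim Y$ for $X=O(Y)$, and $X\simeq Y$ if also $Y\lesssim X$.

\section{Gabriel edges and the theorem of Bern, Mitchell and Ruppert}
\label{gabriel}

We use the following result of \cite{BMR}, in the form given in
\cite[Theorem 2.1]{Bishop}.

\begin{thm}\label{BMR}
Let $T$ be a triangle and $P\subset\partial T$ a finite set containing its
vertices. Consider the open disks whose diameters are the segments into
which $P$ cuts $\partial T$. Suppose that they miss $P$, and that no
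interior point of $T$ is in more than two of them. Then $T$ has a
triangulation by $O(|P|)$ right triangles, whose vertices on $\partial T$
are exactly the points of $P$ and the midpoints of these segments.
\end{thm}

The inscribed circle of $T$ touches $\partial T$ at three {\bf cusps}. The
three circles centered at the vertices and passing through the adjacent
cusps are mutually tangent. They cut $T$ into three {\bf sectors} and a
central region. A sector has an {\bf apex}, an angle $\theta<\pi$, two
straight {\bf legs} and a circular {\bf rim}.

Let $P$ be a finite subset of the edges of a triangulation, containing all
vertices and cusps. A point of $P$ on one leg of a sector is {\bf
supported} there if it lies in none of the open disks whose diameters are
the segments into which $P$ cuts the other leg. If the point is at
distance $R$ from the apex and the segment extends from distance $u$ to
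distance $v$, this condition reads
\begin{equation}\label{support}
(R-u)(v-R)\le (u+v)R(1-\cos\theta).
\end{equation}
It certainly holds if $P$ contains the point at distance $R$ on the other
leg.

\begin{cor}\label{supported}
If every point of $P$ is supported in every sector containing it, then the
triangulation has a nonobtuse refinement with $O(|P|)$ elements.
\end{cor}

\begin{proof}
The disks belonging to the legs of a sector lie inside the circle defining
that sector. So they can contain no boundary point of the triangle except
on these legs, and no three disks of a triangle overlap. Apply Theorem
\ref{BMR} to each triangle. The results agree along common edges.
\end{proof}

\section{Proof of Theorem \ref{lower}}\label{example}

Let $P$ be the vertex set of a Gabriel triangulation conforming to
$\Gamma$, and put $g(z)=\operatorname{dist}(z,P)$. If $z$ is on an edge of
$\Gamma$, then $g(z)$ is attained on that edge. Indeed, $z$ lies on an edge
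of the triangulation, and the disk about $z$ through the nearer endpoint
is contained in the Gabriel disk of that edge.

A {\bf fan} consists of the $m+1$ radii that divide a half-disk into $m$
equal sectors.

\begin{lemma}\label{fan}
Suppose $\Gamma$ contains a fan, and $z,z'$ lie on its first and last
radii, at distance $R$ from the center. Then
$|g(z)^2-g(z')^2|\le 40R^2/m$.
\end{lemma}

\begin{proof}
Put $\theta=\pi/m$. It suffices to show that
$g(z')^2\ge g(z)^2-4R^2\theta^2$ when $z,z'$ are on adjacent radii. Let
$t=g(z)\le R$. We may assume $t>2R\theta$. The open disk of radius $t$
about $z$ misses $P$. Intersecting it with the adjacent radius gives
$$
g(z')\ge\sqrt{t^2-R^2\sin^2\theta}-R(1-\cos\theta)\ge t-2R^2\theta^2/t>0 .
$$
Squaring finishes the proof.
\end{proof}

We shall place half-disks with diameters on the real line, one above the
line and several disjoint ones below it. A {\bf trajectory} is a path that
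follows semicircles concentric with these half-disks, alternately above
and below the line. An interval with center $c$ is a {\bf mirror} if the
trajectory leaving any of its points $x\ne c$ upwards later arrives at
$2c-x$ from above. Define $D_{-1}=D_0=1$ and
$$
m_h=10^4\,4^hD_{h-1}^2\quad(h\ge0),\qquad
k_h=2^hm_h,\quad D_h=2^{k_h+1}D_{h-1}\quad(h\ge1).
$$

Fix $L$. Start with the upper half-disk on $(-1,1)$, which makes $(-1,1)$ a
mirror. We give this mirror height $L$. Given a mirror $(c-r,c+r)$ of
height $h\ge1$, define its children
$$
I_j=(c-2^{1-j}r,\;c-2^{-j}r),\qquad 1\le j\le k_h,
$$
and attach to $I_j$ the lower half-disk on the reflected interval
$2c-I_j$. Then $I_j$ is a mirror: a trajectory from $I_j$ uses the parent
mirror, then the new half-disk, then the parent mirror again. We give
$I_j$ height $h-1$. All the lower half-disks are disjoint, and none lies
under a mirror of height $0$.

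There are $S=k_1\cdots k_L$ mirrors $(c-r,c+r)$ of height $0$. In each, call
$c+r/2$ a {\bf source}. The trajectory from a source has $2^h$ semicircles
in the half-disk attached to its ancestor of height $h$. Their radii are
at most $4D_{h-1}r$, because each point of a child is within four times the
child's radius of the parent's center. The trajectory meets the line
$2^{L+1}$ times. The intervals of length $r$ centered at these points are
swept out by the trajectories from $(c,c+r)$. Such a trajectory cannot be
continued at either end, so it is simple and disjoint from all the others.
Thus we have $2^{L+1}S$ pairwise disjoint intervals.

Put a fan with $m_h$ sectors in each half-disk attached to a mirror of
height $h$. There are at most $S/k_h$ such mirrors for $h\ge1$, so the fans
have $O(S)$ vertices in all. We have $S\le D_L$, and
$\log_2D_h\le D_{h-1}^3$ for $h\ge2$, so $\log^*S\le L+O(1)$. Given $n$, take
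the largest $L$ with $S\le n$. Then $L\ge\log^*n-O(1)$.

Place $\lfloor n/S\rfloor$ disjoint copies of this configuration along the
real line. Move the upper fans up and the lower fans down by $2\epsilon$.
Let $\Gamma$ consist of the fans, the sources, and $n$ horizontal segments
at heights in $(0,\epsilon)$ that extend across all the copies. This is a
PSLG with $O(n)$ vertices.

The function $g$ is $1$-Lipschitz and vanishes at each source. By Lemma
\ref{fan}, within distance $\epsilon$ of any point where the trajectory of a
source meets the real line,
$$
g^2\le\sum_{h=0}^L 2^h\,\frac{40(4D_{h-1}r)^2}{m_h}+o(1)
\le 0.128\,r^2+o(1)\qquad(\epsilon\to0).
$$
The $o(1)$ does not depend on the triangulation. For small $\epsilon$ we get
$g<r/2$ there. So every horizontal segment has a point of $P$ above each of
our disjoint intervals, and
$|P|\ge n\lfloor n/S\rfloor 2^{L+1}S\ge n^22^L$. Replacing $n$ by a constant
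multiple proves Theorem \ref{lower}.

\section{Tubes}\label{tubes}

Every PSLG is contained in a triangulation of a convex polygon of
comparable size. From now on we fix such a triangulation, $n$ denotes its
number of triangles, and ``edge'' means one of its edges.

Vertices and cusps are called {\bf singular}. A {\bf step} is a circular
arc that joins the legs of a sector and is centered at the apex. A {\bf
leaf} is a path of steps that contains no singular point, with consecutive
steps in different triangles. Leaves cross edges at right angles, and the
continuation of a leaf is unique. For a path $\gamma$ made of steps, put
$$
a(\gamma)=\Big(\sum_{\text{steps of }\gamma}(\text{length})^2\Big)^{1/2}.
$$

A {\bf tube} with $k$ steps is a family of leaves that cross the same
sequence of $k$ sectors in the same directions, and whose initial points
fill an open interval. It meets the edges in open intervals
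$J_0,\dots,J_k$, its {\bf cross-sections}. These have a common length $w$,
the {\bf width}, and $J_0,J_k$ are the {\bf ends}. The two bounding paths
$\gamma^-,\gamma^+$ are the {\bf walls}, and their endpoints are the {\bf
corners}. The {\bf play} of the tube is
$$
\rho=a(\gamma^-)\,a(\gamma^+)/w .
$$
As we shall see, it measures how far a path can be bent inside the tube.

Suppose two cross-sections $J_t,J_{t'}$ overlap, with $t<t'$. Then they are
crossed in the same direction. Otherwise the isometry $J_t\to J_{t'}$ would
be a reflection with a fixed point, and the leaf through that point would
retrace itself. Since cross-sections contain no cusps, the overlap persists
forwards and backwards along the whole tube. So $J_0$ meets $J_{t'-t}$, and
the sequence of directed sectors has period $t'-t$.

A {\bf strip} is a tube with disjoint cross-sections. A {\bf ring} is a
tube whose two ends overlap and differ by a translation of length $s>0$,
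and in which no other two cross-sections meet. Given $K\ge1$, a strip is
{\bf stiff} if $\rho\le Kw$. A ring is {\bf stiff} if $\rho\le Ks$,
$w\ge4s$, and all its steps have radius at least $s$.

\begin{thm}\label{count}
For each $K$ there is a $C_0\ge1$ with the following property. A finite
family consisting of $A$ stiff strips and any number of stiff rings, with
disjoint interiors, has at most $C_02^{\log^*n}(n+A)$ cross-sections on any
one edge.
\end{thm}

The next lemma is a version of the bending estimates in
\cite[Sections 15--16]{Bishop}. For a step of a tube, let $\theta$ be its
angle and $R^-<R^+$ the radii of the two walls. Put
$$
\rho_0=\frac1w\sum_{\text{steps}}\theta^2R^-R^+ .
$$

\begin{lemma}\label{bend}
Suppose $P$ contains the endpoints of all cross-sections of a tube, and
$z\in P$ lies in one end, within $\rho_0/5$ of a wall. By adding at most one
point to each cross-section other than the ends, we can make $z$ supported
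in the adjacent sector of the tube, and every new point supported in both
its sectors.
\end{lemma}

\begin{proof}
Follow the tube from $z$, and at each step move toward the nearer wall by
$\Delta=\theta^2R^-R^+/(5w)$, or by less if that reaches the wall. The wall
is reached within the tube. It suffices to check \eqref{support} when
$u<R<v$. Then $(u,v)\subset(R^-,R^+)$, and one of $u,v$ is within $\Delta$
of $R$. So the left side is at most $\Delta(v-u)$. Now use
$(u+v)/(v-u)\ge R^+/w$, $R\ge R^-$ and $1-\cos\theta\ge\theta^2/5$.
\end{proof}

We say that the tube {\bf absorbs} $z$. Note that adding points to $P$
never destroys the support of a point already present.

\begin{lemma}\label{tiles}
There is an absolute constant $K$ with the following property. Let
$0<s\le\infty$. A tube whose walls contain no vertex can be cut lengthwise
into finitely many tubes, called {\bf tiles}, such that every tile has
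$\rho_0\ge5\min(w,s)$, and all but $O(1)$ of them have $\rho\le K\min(w,s)$.
Here $w$ is the width of the tile.
\end{lemma}

\begin{proof}
Consider the half of the tube next to one wall, and label its leaves by the
distance $x$ from that wall. At each step the radius $R(x)$ either equals
$R(0)+x$ or stays in $[R(0)/2,R(0)]$. If $\sigma$ is the sum of $\theta^2$
over steps of the first kind, then
$$
a(x)^2\simeq a(0)^2+\sigma x^2,\qquad
\sum\theta^2R(x)R(x')\gtrsim a(0)^2+\sigma xx' .
$$
Cut this half at $x=a(0)/\sqrt\sigma$, if that value occurs. Then
$\rho\lesssim\rho_0$ for every subtube of either part. In each of the at
most four parts, cut off successive tiles as wide as possible subject to
$\rho_0\ge5\min(w,s)$. The radii are bounded below, so this terminates.
Equality holds for all but the last tile of each part.
\end{proof}

\section{Proof of Theorem \ref{upper}: reduction to Theorem \ref{count}}
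\label{reduction}

Take $K$ from Lemma \ref{tiles} and $C_0$ from Theorem \ref{count}, and put
$\Lambda=\lceil 6C_0n2^{\log^*n}\rceil$. We will construct a set $P$ as in
Corollary \ref{supported} with $O(n\Lambda)$ points. We begin with the
selection argument of \cite[Section 8]{Bishop}.

\begin{lemma}\label{hit}
There are $O(n)$ pairwise disjoint tubes with $2\Lambda$ steps such that
every leaf with $6\Lambda$ steps meets the closure of one of them.
\end{lemma}

\begin{proof}
For each singular point $z$ and each direction from $z$ along an edge,
choose a widest tube with $2\Lambda$ steps that has a cross-section starting
at $z$ in that direction, if there is one. A leaf with $2\Lambda$ steps lies
in a tube of maximal width, which has a cross-section with a singular
endpoint. So it meets a chosen tube. Hence a leaf with $6\Lambda$ steps
contains an entire leaf of a chosen tube.

Set aside a widest chosen tube, and remove from each of the others all
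leaves that meet its closure. Since the others are no wider, what is left
of each is a single tube or empty. Repeat with the remaining tubes. The
tubes set aside are as required.
\end{proof}

A {\bf block} is a strip with $\Lambda$ steps. Consider a tube of width $w$
from Lemma \ref{hit}. Let $p\in[1,\Lambda]$ be least such that $J_p$ meets
$J_0$, and let $s<w$ be the length of the translation between them. When
$s>0$, use coordinates $(x,t)$, with $0<x<w$ the position in $J_t$, such
that $(x,t+p)$ and $(x+s,t)$ are the same point.

\smallskip
\emph{Case 1: there is no such $p$.} Keep the first $\Lambda$ steps as a
block.

\emph{Case 2: $s=0$.} All the leaves are closed curves, and we call the tube
{\bf periodic}. If a wall of our tube contains a vertex, then all its
leaves circle that vertex, so this happens only in Case 2.

\emph{Case 3: $s>0$ and $wp/s\le100\Lambda$.} Keep $(0,s)\times[0,\Lambda]$.
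This is a block. Indeed, suppose $J_t$ meets $J_0$ with $t\le\Lambda$. A
word of length at least $p+t$ with periods $p$ and $t$ has period
$d=\gcd(p,t)$ \cite{FW}. So $J_d$ is $J_0$ translated by $sd/p$, and $d=p$
by minimality. Thus overlaps occur only at multiples of $p$, and they
disappear when the width is reduced to $s$.

\emph{Case 4: $s>0$ and $wp/s>100\Lambda$.} Consider the {\bf windings}
$[ms,(m+1)s]\times[0,p]$ for integers $1\le m\le w/s-2$. All their radii are
at least $s$. Let $a(x)$ be the value of $a$ on the leaf $\{x\}\times[0,p]$.
Call a winding {\bf loose} if $a(x)\le2\sqrt K\,s$ throughout, and {\bf
tight} if $a(x)>2\sqrt K\,s$ throughout. As $a(x)$ is convex, at most two
windings are neither, and the loose ones are consecutive. The loose
windings form one long strip of width $s$. Cut it into blocks, leaving fewer
than $\Lambda$ steps over. The tight windings form at most two {\bf tight
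tubes} $(x_1,x_2)\times[0,p]$. There is at least one block or tight tube,
and a leaf passing through all the windings spends only $O(\Lambda)$ steps
outside their closures.

\smallskip
Apply Lemma \ref{tiles} to each block with $s=\infty$, and to each tight
tube with its own $s$. By Lemma \ref{hit} and the four cases, there is a
constant $C$ such that
\begin{equation}\label{intercept}
\begin{gathered}
\text{every leaf with $C\Lambda$ steps meets the closure of a periodic tube}\\
\text{or runs the full length of the closure of a tile.}
\end{gathered}
\end{equation}

Next we count tiles. In a tight tube, all but $O(1)$ tiles satisfy
$4Ks^2/w\le\rho\le Ks$. These have $w\ge4s$, so they are stiff rings. Four
consecutive loose windings also form a stiff ring. Apply Theorem
\ref{count} with $A=0$ and sum over the at most $3n$ edges. We find that the
tiles of the tight tubes and the loose windings have $O(n\Lambda)$ steps in
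all. In particular there are $O(n)$ blocks. If $A$ of their tiles are stiff,
a second application gives
$$
A\Lambda\le3nC_02^{\log^*n}(n+A)\le\tfrac12\Lambda(n+A).
$$
So $A\le n$, and the blocks contain $O(n)$ tiles.

Put into $P$ the singular points and the endpoints of all cross-sections of
tiles and periodic tubes. This gives $O(n\Lambda)$ points, and only cusps
and corners of tiles can fail to be supported. From each of these, start a
path of steps into each sector where it lacks support, adding the endpoints
of the steps to $P$. Stop the path when it reaches the boundary of the
polygon or one of the original points of $P$, or when it is about to enter
a tile through an end. No path starts in the interior of a tile or of a
periodic tube. So by \eqref{intercept} each path stops after $O(\Lambda)$
steps.

A path that enters a tile can be absorbed by Lemma \ref{bend}. This is
immediate for a tile of a block. Suppose a path enters a tight tube at
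$(x,0)$. Either $x\le x_1+s$, or this point is $(x-s,p)$ and must be the
corner at which the path starts. In both cases it is within $s$ of a wall
of some tile, hence within $\min(w,s)$ of a wall of the tile it enters. The
other end is symmetric.

Now every point is supported. In each tight tube, the paths from all but
$O(1)$ corners enter the same tight tube at once, and each adds at most $p$
points. These paths add $O(n\Lambda)$ points in total. There are $O(n)$
other paths, each adding $O(\Lambda)$ points. Thus $|P|=O(n\Lambda)$, and
Theorem \ref{upper} follows from Corollary \ref{supported}.

\section{Overview of the proof of Theorem \ref{count}}\label{overview}

Fix an edge $e$ and cut the tubes where they cross it. Most of the
resulting arches return to the side of $e$ from which they left, so they
act on $e$ as reflections $x\mapsto2c-x$. In Section \ref{arches} we group
nested arches into chains. In Sections \ref{bands}--\ref{centers} we show
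that the center $c$ is nearly constant along a chain, with errors measured
in units of the play. Chains therefore behave like the half-disks of
Section \ref{example}. We sort them into $\log^*n+O(1)$ levels, and in
Sections \ref{patterns} and \ref{doubling} we show that each level can at
most double the number of crossings of $e$. From here on, constants may
depend on $K$.

We first normalize the family. If a ring with $p$ steps has $J_t\subset e$,
replace it by the ring whose leaves start at $(x,t)$, $0<x<w-s$, and have
$p$ steps. The radii of its walls grow by a factor of at most $2$. Ignore
tubes that miss $e$. Then narrow every tube slightly and increase $K$. We
may thus assume that all walls are leaves, that the closed tubes touch one
another or themselves only along their ends, and that every ring has its
ends on $e$ and satisfies $\rho\le Ks$ and $s\le w/2$.

Place a {\bf mark} in the central region of each triangle, and another in
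each sector, closer to the apex than any of the tubes. There are $4n$
marks. An {\bf edge segment} is a subsegment of an edge.

Let $D$ be a domain bounded by edge segments and by steps of walls. The
edges cut $D$ into {\bf cells}. An unmarked cell is the region between two
steps of one sector, so its two straight sides have equal length. A step on
$\partial D$ is {\bf exposed} in $D$ if it borders a marked cell. That cell
extends from the step to the apex or to the rim of the sector, and contains
the corresponding mark. So $q$ marks expose at most $3q$ steps.

\begin{lemma}\label{pocket}
Let $\gamma$ be a leaf contained in a wall, and let $\sigma$ be an edge
segment joining its endpoints.

{\rm(a)} Suppose $\gamma\cup\sigma$ bounds a Jordan domain $D$ containing
$q$ marks, and let $E$ be the total length of the exposed steps. Then
$|\sigma|\le E\le\sqrt{3q}\,a(\gamma)$, and every edge segment in
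$\overline D$ has length at most $3E$.

{\rm(b)} If $\gamma\cup\sigma$ lies in a simply connected region containing
$q$ marks, then $|\sigma|\lesssim\sqrt q\,a(\gamma)$.
\end{lemma}

\begin{proof}
(a) The edge segments that are crosscuts of $D$ divide it into regions
forming a tree, which we root at $\sigma$. Each region is a single unmarked
cell or a union of marked cells. The segment by which we enter a region is
no longer than the sum of its exposed steps and its other bounding
crosscuts. For an unmarked cell this is clear, and otherwise it is the
triangle inequality. By induction, $\sigma$ and all crosscuts have length at
most $E$, and each marked region has perimeter at most $2E$. Hence each
component of the intersection of an edge with $D$ has length at most $E$.
An edge segment in $\overline D$ is covered by $\sigma$ and the closures of
two such components. The bound on $E$ is the Cauchy--Schwarz inequality.

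(b) Cut $\gamma$ where it meets $\sigma$. Each resulting arc, with the
segment joining its ends, bounds a Jordan domain. Any two of these domains
are nested or disjoint after $\sigma$ is removed. The closures of the
maximal ones cover $\sigma$, and each meets $\sigma$ in a segment. Apply (a)
to them and sum using the Cauchy--Schwarz inequality.
\end{proof}

\section{Arches and chains}\label{arches}

An {\bf arch} is the part of a tube between consecutive cross-sections on
$e$, which are its {\bf feet}. In the plane slit along $e$, the closed
arches are disjoint. By the Cauchy--Schwarz inequality, the plays of the
arches of a tube sum to at most the play of the tube. In particular every
arch has $\rho\le Kw$, so one of its walls has $a\lesssim w$.

Each wall of an arch cuts off a bounded part of the slit plane, and with it
an interval of the boundary of the slit. Half the length of this interval
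is the {\bf radius} of the wall. Let $r=r(\alpha)$ be the radius of the
inner wall of the arch $\alpha$; the outer wall has radius $r+w$. The two
intervals have the same midpoint $c=c(\alpha)$, the {\bf center}. In terms
of arclength on the boundary of the slit, the leaves of $\alpha$ join $x$ to
$2c-x$.

We call $\alpha$ a {\bf U-arch}, {\bf G-arch} or {\bf C-arch} according as
it encloses zero, one or both endpoints of $e$. For U-arches we use one
linear coordinate on $e$ for both sides. The {\bf order} of $\alpha$ is the
power of two $N$ such that $\alpha$ encloses at least $N$ and fewer than $2N$
marks. By Lemma \ref{pocket}(a), each wall $\gamma$ of $\alpha$ has radius
$\lesssim\sqrt N\,a(\gamma)$. Hence $r(r+w)\lesssim N\rho w$, and so
\begin{equation}\label{basic}
r\lesssim N\rho,\qquad r\lesssim\sqrt N\,w .
\end{equation}
The C-arches are nested and have $|e|/2\le r<r+w\le|e|$, so there are only
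$O(\sqrt n)$ of them. We now consider only the other arches.

Two arches of the same order and type are in the same {\bf chain} if one
encloses the other. This is an equivalence relation, since an arch cannot
enclose two unnested arches of its own order. By \eqref{basic}, there is a
$c_1>0$ such that consecutive arches of a chain have inner radii satisfying
\begin{equation}\label{growth}
r'\ge r+w\ge(1+c_1/\sqrt N)\,r .
\end{equation}
A {\bf gap} is the region between two consecutive walls of a chain. The gaps
occupied by arches contain no marks.

\begin{lemma}\label{gaps}
There are $O(n/N)$ chains of order at least $N$. If a mark lies in gaps of
two different U-chains, then one chain has smaller order, and everything it
encloses lies in that gap of the other chain. In all, $O(n/M)$ gaps contain
at least $M$ marks. Consequently
\begin{equation}\label{gapsum}
\sum_{\text{all gaps}}(\text{number of marks in the gap})^{2/3}\lesssim n .
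\end{equation}
\end{lemma}

\begin{proof}
Different chains of the same type and order enclose disjoint sets of marks.
This gives the first claim, and shows that two U-chains sharing a mark have
different orders. The outermost arch of the chain of smaller order encloses
the mark but no arch of the other chain, so it lies in the gap. This gap
then has more than twice as many marks as any gap of the smaller chain.
Hence the gaps of U-chains with a number of marks in $[M,2M)$ have no marks
in common. The gaps of all G-chains about one endpoint are disjoint.
Summing over dyadic $M$ finishes the proof.
\end{proof}

\section{Bands}\label{bands}

In Sections \ref{bands}--\ref{bandcenters} we fix a chain and number its
walls $\gamma_1,\gamma_2,\dots$ from the inside out. Put $a_j=a(\gamma_j)$,
let $c(j)$ be the center of the arch having $\gamma_j$ as a wall, and let
$x_j$ be the total width of the arches of the chain enclosed by $\gamma_j$.

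The {\bf band} $B(j,k)$ is the closed region of the slit plane between
$\gamma_j$ and $\gamma_k$. A {\bf rung} of it is an edge segment in it that
joins $\gamma_j$ to $\gamma_k$ and meets them only at its endpoints. Rungs
have length at least $|x_j-x_k|$, and we orient them outwards. The first and
last rungs lie on $e$. Two consecutive rungs bound a {\bf hole}. A hole has
two {\bf chords}, the straight segments joining the endpoints of these rungs
on $\gamma_j$ and on $\gamma_k$. It is {\bf plain} if it is a single
unmarked cell.

In a hole that is not plain, each chord is no longer than the sum of the
exposed steps of the corresponding wall in that hole. To see this, use Lemma
\ref{pocket}(a) to shortcut the parts of the wall cut off by edge segments
with both ends on it. All the remaining steps are exposed.

For each hole we choose an orientation preserving isometry between the lines
of its two rungs. Let $u,u'$ be their unit directions. If these make an
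angle at most $1$, put $\beta=(u+u')/(1+u\cdot u')$ and match points $z,z'$
when $\beta\cdot z=\beta\cdot z'$. This is an isometry because
$\beta\cdot u=\beta\cdot u'=1$. If the angle is larger, match the endpoints
of the shorter chord. The composition over all holes of $B(j,k)$ has the
form $x\mapsto2c(j,k)-x$, which defines $c(j,k)=c(k,j)$. We also put
$c(j,j)=c(j)$.

Now fix a band $B$. A mark near an apex belongs to one sector, and a central
mark belongs to three. For each mark in $B$ and each of its sectors, choose
a leg not on $e$. Follow this leg from the apex or from the rim,
respectively, for as long as it stays in $B$. The resulting segment is a
{\bf spoke}. Its {\bf size} $f(j)$ at $\gamma_j$ is the length of the longest
step of $\gamma_j$ in that sector which ends on the spoke, or $0$ if there is
none. For a band $B'\subset B$, let $F_j(B')$ be the sum of the sizes at
$\gamma_j$ of the spokes whose marks lie in $B'$. If $\gamma_j$ bounds $B'$,
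its steps exposed in $B'$ have total length at most $F_j(B')$. A sector has
at most two spokes, so $F_j(B')\lesssim\sqrt q\,a_j$ if $B'$ contains $q$
marks.

\begin{lemma}\label{first}
Let $B(j,k)\subset B'\subset B$ and write $F_j=F_j(B')$. Then
$|c(j,k)-c(j)|\lesssim F_j$, and the lengths of any two rungs of $B(j,k)$
differ by at most $F_j+F_k$.
\end{lemma}

\begin{proof}
In a plain hole the rungs have equal length, and our isometry matches the
endpoints of both chords. In any other hole the rungs differ in length by at
most the sum of the two chords. So under either rule, the isometry fails to
match the endpoints of a chord by at most twice the length of that chord.
Now sum over the holes.
\end{proof}

\begin{lemma}\label{second}
There is a $c_2>0$ with the following property. Let $j<k\le l$ or
$j>k\ge l$, let $B(j,l)\subset B'\subset B$, and put $\ell=|x_j-x_k|$. If
$\ell>0$ and $F_j+F_k\le c_2\ell$, then
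$$
|c(j,k)-c(j,l)|\lesssim F_jF_k/\ell .
$$
\end{lemma}

\begin{proof}
Call a hole of $B(j,k)$ inactive if it lies in an unmarked cell of
$B(j,l)$, and active otherwise. The two steps of a plain active hole end on
a spoke of a mark in $B(j,l)$, and different such holes use different
spokes. So the chords of the active holes have total length $\lesssim F_j$
on $\gamma_j$ and $\lesssim F_k$ on $\gamma_k$. In any hole, $|u-u'|$ is at
most the sum of the two chords divided by $\ell$. Thus the angles of the
active holes have sum $\Theta\lesssim(F_j+F_k)/\ell$. We choose $c_2$ so that
$\Theta\le1$.

We claim that no edge segment in $B(j,l)$ with both ends on $\gamma_j$ meets
$\gamma_k$. Otherwise take one that cuts off a minimal region. It begins and
ends with two rungs of $B(j,k)$ that have opposite directions. By minimality
all holes between these rungs are active, so $\Theta\ge\pi$, a
contradiction.

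Hence each inactive hole extends to a plain hole of $B(j,l)$, with the same
isometry. Every other hole of $B(j,l)$, with vector $\beta$, corresponds to a
succession of active holes, with vectors $\beta_1,\dots,\beta_m$. Choose any
points $z_0,\dots,z_m$ on their rungs. The two isometries to be compared
differ by a translation of length
$$
\Big|\sum_{t=1}^m(\beta_t-\beta)\cdot(z_t-z_{t-1})\Big|
\lesssim\Theta\sum_{t=1}^m|z_t-z_{t-1}| .
$$
Taking all the points on $\gamma_j$, or all on $\gamma_k$, and summing gives
the bound $\Theta\min(F_j,F_k)\lesssim F_jF_k/\ell$.
\end{proof}

\section{Good walls}\label{good}

Let $I$ be an interval of indices, and put $\ell(I)=x_{\max I}-x_{\min I}$.
Let $q_j$ be the number of marks between $\gamma_j$ and $\gamma_{j+1}$, and
let $q(I)$ be the sum of the $q_j$ over the gaps adjacent to walls with
index in $I$. Fix a small constant $\eta\in(0,1/8)$. A wall is {\bf good} if,
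for every $I$ containing its index, the sum of $q_j^{2/3}$ over these gaps
is at most $\eta|I|$. An arch is good if both its walls are.

Any family of intervals has a subfamily with the same union that covers each
point at most twice. So by \eqref{gapsum}, only $O(n)$ arches in all chains
fail to be good.

Suppose $I$ contains a good index and $I'\subset I$ is an interval with
$|I'|\ge|I|/2$. Then
\begin{equation}\label{cold}
\sqrt{q(I)}\;\min_{j\in I'}a_j\lesssim\eta^{3/4}|I|^{-1/4}\ell(I).
\end{equation}
Indeed, $q(I)\le(\eta|I|)^{3/2}$, so $q(I)=0$ unless $|I|\ge8$. In that case
$I'$ contains both walls of at least $|I|/8$ arches, and the narrowest of
these has a wall with $a_j\lesssim\ell(I)/|I|$.

In this section all edge segments lie between the first and last walls of
the chain. The {\bf range} of an edge segment is the interval of indices of
the walls it meets. If it has range $I$ and both its endpoints are on
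$\gamma_j$, then Lemma \ref{pocket}(b) bounds its length by
$O(\sqrt{q(I)}\,a_j)$.

\begin{lemma}\label{once}
If $\eta$ is small enough, a rung meets each good wall at most once.
\end{lemma}

\begin{proof}
Otherwise a good wall cuts the rung into at least four pieces, lying
alternately on its two sides. Choose two consecutive pieces, neither first
nor last, whose union has the shortest range $I$. The piece before them
reaches at least as many walls as the second of them, and the piece after
them reaches at least as many as the first. So a subsegment with range $I$
travels three times between the extreme walls of $I$. Let $j\in I$ minimize
$a_j$. The middle trip is contained in a segment of positive length, with
range $I$ and both ends on $\gamma_j$. Its length is at least $\ell(I)$, but
it is $O(\eta^{3/4}\ell(I))$ by \eqref{cold}. This is a contradiction.
\end{proof}

\begin{lemma}\label{compare}
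Let $\sigma$ be an edge segment with range $I$, each of whose endpoints lies
on a good wall with index $\min I$ or $\max I$. If the range of an edge
segment $\sigma'$ contains $I$, then $|\sigma|\le C_1|\sigma'|$, where
$C_1\ge1$ is a constant.
\end{lemma}

\begin{proof}
Note that $\ell(I)\le|\sigma'|$. Start from an endpoint of $\sigma$, say on
the wall with index $\min I$. Let $I_t$ consist of the first $\min(2^t,|I|)$
indices of $I$. Let $j_t\in I_t$ minimize $a_j$, with ties broken by a fixed
ordering, and let $z_t$ be the first point of $\sigma$ on $\gamma_{j_t}$.

If $j_{t+1}\ne j_t$, then $[z_t,z_{t+1}]$ has range in $I_{t+1}$. It consists
of a segment with both ends on $\gamma_{j_t}$, followed by a rung of
$B(j_t,j_{t+1})$. The segment $\sigma'$ contains a rung $\sigma'_t$ of the
same band. By Lemma \ref{first} and \eqref{cold},
$$
|z_{t+1}-z_t|\le|\sigma'_t|+O\big(\sqrt{q(I_{t+1})}\,a_{j_t}\big)
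\le|\sigma'_t|+O(2^{-t/4}\ell(I)).
$$
The $\sigma'_t$ do not overlap. So $\sigma$ reaches the wall that minimizes
$a_j$ over $I$ within length $O(|\sigma'|)$. The same holds from the other
endpoint. What remains has both ends on that wall, and has length
$O(\ell(I))$ by \eqref{cold}.
\end{proof}

\section{A packing lemma}\label{packing}

Consider a finite ordered set of times. A {\bf weighting} $g$ assigns a
nonnegative number to each transition between consecutive times. For an
interval of times $\omega$, let $g(\omega)$ be the largest weight of a
transition within $\omega$, or $0$ if there is none.

\begin{lemma}\label{pack}
Suppose each of $m$ items is alive during an interval of times, has a
positive size at each such time, and belongs to a fixed class. Suppose that
at each time the living items of a class have comparable sizes, and only
$O(1)$ classes have a living item with size in any given interval
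$[\delta,2\delta]$. Let $H_j$ be the sum of the squared sizes at time $j$.
Then there is a weighting $g$ of total weight $O(m)$ such that, whenever
$j\in\omega$, the items alive at $j$ but not throughout $\omega$ have total
size at most $\sqrt{g(\omega)H_j}$ at time $j$.
\end{lemma}

\begin{proof}
List all births and deaths in order of time, breaking ties arbitrarily. The
height $h$ of such an event is the larger of the populations of its class
just before and just after it. For $k=1,2,4,\dots$, give it $k$-cost
$\sqrt{k/h}$ if $h\ge k$, and $0$ otherwise. The costs of one event sum to
$O(1)$. For each $k$, scan the transitions in order, and add $k$ to the
weight of a transition whenever the $k$-cost accumulated since the last such
addition reaches $k$. Also add $1$ to each transition containing an event.
The total weight is $O(m)$.

Suppose $\omega$ contains an event, and let $k$ be the least power of two
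exceeding $g(\omega)$. Then the $k$-cost of $\omega$ is less than $k$.
Consider a class with $h$ living items at time $j$, of size
$\simeq\delta$, of which $b$ are not alive throughout $\omega$. Note that
$h\delta^2\lesssim H_j$.

If $h\ge2k$, then on one side of $j$ the class has at least $b/2$ events in
$\omega$, and the nearest $\lceil b/2\rceil$ of them have heights in
$[h/2,2h]$. Summing over these classes gives $\sum b\sqrt{k/h}\lesssim k$,
and so $\sum b\delta\lesssim\sqrt{kH_j}$.

If $h<2k$, then $b\delta\lesssim\min(k\delta,H_j/\delta)$. There are $O(1)$
classes for each dyadic value of $\delta$, so these classes also contribute
$O(\sqrt{kH_j})$. Multiplying $g$ by a constant finishes the proof.
\end{proof}

\begin{lemma}\label{spokes}
Take any set of good walls in $B$ as the times, and fix $m$ spokes. There is
a weighting $g$ of total weight $O(m)$ with the following property. Whenever
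$j\in\omega$, those of the $m$ spokes whose marks lie in the band spanned by
$\omega$ have total size at most $\sqrt{g(\omega)}\,a_j$ at $\gamma_j$.
\end{lemma}

\begin{proof}
We represent the spokes by items. We always split an item in two at the
transition containing the mark of its spoke. Then an item whose mark lies in
the band of $\omega$ is not alive throughout $\omega$.

Follow a spoke of angle $\theta$ in the direction of its apex. Let $z'$ be
the first point by which it has met both extreme walls of its range. Let $z$
be the last point up to $z'$ on the other extreme wall (so $z=z'$ if there is
only one wall). Let $R^*$ be the distance from $z$ to the apex. Then $[z,z']$
has the same range as the spoke, and has length at most $R^*$. For a time $j$
in this range, write $f(j)=\theta R(j)$.

\emph{Times with $R(j)\ge R^*$.} For each integer $u\ge0$, the times with
$2^uR^*\le R(j)<2^{u+1}R^*$ form at most two intervals. On each of them we
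create an item of constant size $2^{u+1}\theta R^*$, in family $u$. At such a
time the spoke also meets $\gamma_j$ in $[z,z']$. By Lemma \ref{compare},
consecutive meetings with $\gamma_j$ are at most $C_1R^*$ apart. So
$\gamma_j$ has $\gtrsim2^u$ steps of length at least $f(j)/2$ in this sector.
Family $u$ therefore has $H_j\lesssim2^{-u}a_j^2$. Apply Lemma \ref{pack} to
it, with classes given by dyadic size, to get a weighting $g_u$. With
$g=\sum_u2^{-u/2}g_u$, family $u$ contributes
$O(2^{-u/4}\sqrt{g(\omega)}\,a_j)$, which is summable in $u$.

\emph{Times with $R(j)<R^*$.} These form an interval, on which we create an
item of size $f(j)$. The corresponding points lie on the rung $[z,z']$, so
$R(j)$ is monotone by Lemma \ref{once}. We treat the items with $R$
decreasing; the others are symmetric. If two such items, with radii $R$ and
$R'$, are alive at times $j<k$, then Lemmas \ref{once} and \ref{compare} give
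\begin{equation}\label{sync}
R'(j)-R'(k)\le C_1\big(R(j)-R(k)\big)\le C_1R(j).
\end{equation}

Go through the times in order. Whenever two living unpaired items satisfy
$2C_1R\le R'$ and $f\le2f'$, pair them until one of them dies. At most $m$
pairs are ever formed. Let $\delta$ be the value of $f'$ when the pair is
formed. By \eqref{sync}, $\delta/2\le f'\le\delta$ and $f\le2\delta$ while the
pair lasts. During that period replace both members by items of constant
size $2\delta$, classified by dyadic size. Each period in which an item is
unpaired becomes a separate item. These are put in further classes according
to the dyadic value of $\theta$.

Two unpaired items whose angles are within a factor $2$ must have comparable
radii, and hence comparable sizes. Two whose sizes are within a factor $2$
must also have comparable radii, and hence comparable angles. So Lemma
\ref{pack} applies, with $O(m)$ items and $H_j\lesssim a_j^2$. Adding our
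weightings and multiplying by a constant proves the lemma.
\end{proof}

\section{Centers in a band}\label{bandcenters}

\begin{lemma}\label{band}
Let $B$ be a band with inner wall $\gamma_b$ and $q$ marks, and let
$\mathcal A$ be a set of good arches of the chain in $B$. Call a spoke {\bf
significant} if $f(j)>q^{-2/3}a_j$ for some wall $\gamma_j$ of an arch in
$\mathcal A$, and let $m\le3q$ be the number of significant spokes. Then there
is a number $\bar c$ such that
$$
\sum_{\alpha\in\mathcal A}\frac{|c(\alpha)-\bar c|}{\rho(\alpha)}
\lesssim m+q^{2/3},
\qquad |\bar c-c(b)|\lesssim\sqrt q\,a_b .
$$
\end{lemma}

\begin{proof}
If $q=0$, all the centers are equal. Otherwise take the walls of the arches
in $\mathcal A$ as times, and apply Lemma \ref{spokes} to the significant
spokes. For each dyadic $t\le q$, choose at most $q/t$ transitions so that
every interval of times whose band has at least $t$ marks contains one of
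them. Add $36t^2q^{-4/3}$ to their weights. This accounts for the other
spokes and adds $O(q^{2/3})$ to the total. Finally, add to the weight of each
transition the weights of its neighbors, so that only transitions between
different arches need be considered, and multiply by a constant.

We build a binary tree of {\bf windows}. The root is $\mathcal A$. A window
$\omega$ with more than one arch is split at a transition between arches
that has the largest weight, and we call this weight $k(\omega)$. Then
\begin{equation}\label{weights}
\sum_\omega k(\omega)\lesssim m+q^{2/3},\qquad
F_j\le\sqrt{k(\omega)}\,a_j\quad\text{for walls $\gamma_j$ of $\omega$,}
\end{equation}
where $F_j$ refers to the band spanned by $\omega$.

In any window $\omega$, let $\gamma_o$ be the wall with least $a_o$, with ties
broken by a fixed ordering. Let $\gamma_j$ be a wall of $\omega$ with
$x_j\ne x_o$ that minimizes $a_j/|x_j-x_o|$, and call the minimum $\kappa$.
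Put $c_\omega=c(o,j)$. If $\omega$ is a single arch, this is its center. Every
wall $\gamma_u$ of $\omega$ has $a_u\ge\frac12(a_o+\kappa|x_u-x_o|)$. Since
$$
\frac{w}{(a_o+\kappa y)(a_o+\kappa(y+w))}
=\int_y^{y+w}\frac{dt}{(a_o+\kappa t)^2},
$$
we obtain
\begin{equation}\label{integral}
\sum_{\alpha\in\omega}\frac1{\rho(\alpha)}\le\frac8{a_o\kappa}.
\end{equation}

Let $\omega'$ be the parent of $\omega$, with corresponding indices $o',j'$,
and put $k=k(\omega')$. We claim that
\begin{equation}\label{parent}
|c_\omega-c_{\omega'}|\lesssim k\,a_o\kappa .
\end{equation}
Comparing $c(o,j)$, $c(o)$, $c(o,o')$, $c(o')$ and $c(o',j')$ in turn by Lemma
\ref{first} gives the bound $O(\sqrt k\,a_o)$. This suffices if
$2\sqrt k\,\kappa>c_2$, so suppose that $2\sqrt k\,\kappa\le c_2$.

Call a pair $(u,v)$ of walls of $\omega'$ admissible if
$\max(a_u,a_v)\le\kappa|x_u-x_v|$ and $\min(a_u,a_v)\le a_o$. By Lemma
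\ref{second}, moving one member of an admissible pair away from the other,
within $\omega'$, changes $c(u,v)$ by $O(ka_o\kappa)$. Two admissible pairs
with a common member can both be extended in this way to the same pair, so
their values differ by $O(ka_o\kappa)$. If $o'=o$, put $z=j$. Otherwise $o'$
lies outside $\omega$, and we let $z$ be whichever of $o,j$ is farther from
$o'$. The pairs $(o,j)$ and $(z,o')$ are admissible, and hence so is
$(o',j')$, by the choice of $j'$. This proves \eqref{parent}.

Summing along the branches of the tree, \eqref{weights}--\eqref{parent} give
the first estimate of the lemma with $c_{\mathcal A}$ in place of $\bar c$.

Now let $o,j,\kappa$ belong to the root. For some $k\lesssim m+q^{2/3}$ we have
$F_u(B)\le\sqrt k\,a_u$ at all times $u$. Put $\bar c=c(b,\max(o,j))$ if
$2\sqrt k\,\kappa\le c_2$, and $\bar c=c(b,o)$ otherwise. Lemma \ref{second} or
Lemma \ref{first}, respectively, gives
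$|\bar c-c_{\mathcal A}|\lesssim ka_o\kappa$. So by \eqref{integral} the first
estimate holds for $\bar c$. The second follows from Lemma \ref{first}.
\end{proof}

\begin{cor}\label{Garches}
There are $O(n)$ G-arches.
\end{cor}

\begin{proof}
Put the origin at the enclosed endpoint of $e$. The feet of a G-arch differ
by a translation of length $2|c|$. They are disjoint unless the arch is an
entire ring, so in either case $\rho\lesssim|c|$. In a chain of order $N$,
Lemma \ref{band} then shows that all but $O(N)$ good arches have
$|c-\bar c|\le|c|/2$. These satisfy
$|\bar c|\lesssim r\lesssim N\rho\lesssim N|\bar c|$, so by \eqref{growth} there
are $O(\sqrt N\log2N)$ of them. Sum over the two endpoints and over dyadic
$N\le4n$.
\end{proof}

\section{Levels and approximate centers}\label{centers}

Let $M_0=1$, let $M_1$ be a sufficiently large constant power of two, and put
$M_{i+1}=2^{\lfloor M_i^{0.1}\rfloor}$ for $i\ge1$. An arch or chain of order
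$N$ has {\bf level} $i$ if $M_i\le N<M_{i+1}$. The levels that occur are less
than some $L\le\log^*n+O(1)$.

Discard all C-arches, all G-arches and all arches that are not good. In each
U-chain of order $N$, also discard the $\lceil N^{0.7}\rceil$ innermost and
the $\lceil N^{0.7}\rceil$ outermost arches. So far we have discarded $O(n)$
arches. Discarding does not change the chains or their gaps. By
\eqref{growth}, for large $N$ the radius grows by a factor
$\exp(\Omega(N^{0.2}))$ across each of the two discarded groups.

Cut each U-chain of level at least $i$ at all gaps containing at least
$M_{i+1}$ marks, and call the parts {\bf $i$-pieces}. A chain of level $i$ is
a single $i$-piece. By Lemma \ref{gaps}, for $N\le M_{i+1}$ there are $O(n/N)$
$i$-pieces of order at least $N$. The $i$-pieces of level greater than $i$
span disjoint bands, since no gap of one has enough marks to contain
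another.

\begin{lemma}\label{ci}
After discarding $O(n)$ more arches, we can find for each $i$ a function
$c_i$, constant on every $i$-piece, such that
$$
\sum\frac{|c(\alpha)-c_i(\alpha)|}{\rho(\alpha)}\lesssim n,
$$
where the sum is over all remaining arches of level at least $i$.
\end{lemma}

\begin{proof}
For pieces of level greater than $i$, apply Lemma \ref{band} to each piece and
use the disjointness of their bands. We can also apply it to each chain of
level $0$, at a cost of $O(1)$ per chain. It remains to treat the chains of
level $i\ge1$. Here one mark may lie in the bands of many chains, so we must
count significant spokes more carefully. On such a chain, of order $N$, let
$c_i$ be the center of the innermost arch.

\emph{Layers.} A layer consists of the remaining arches with $R\le r<NR$,
where $R$ is an integer power of $N$. It has $O(\sqrt N\log N)$ arches. For a
nonempty layer, take the outermost arch of the chain with outer radius at
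most $R/N^3$. Let $\alpha^*$ be the innermost arch enclosing the same marks as
that one, and let $r^*$ be its outer radius. The band of the layer extends
from the wall of $\alpha^*$ with the smaller value of $a$ to the last wall of
the layer. Call the layer marked if this band contains a mark.

A marked gap in the band is followed by an arch that is either in the layer
or has outer radius between $R/N^3$ and $NR$. So each marked gap lies in the
bands of $O(1)$ layers. We now discard, in turn:
\begin{enumerate}
\item the last arch of each marked layer, shortening its band accordingly;
\item every marked layer with at most $40$ arches or more than $N^{0.6}$
marks in its band;
\item the outermost marked layer that is left.
\end{enumerate}
This costs $O(1)$ arches per marked gap and $O(N^{0.9}\log N)$ per chain,
which is $O(n)$ over all levels.

Apply Lemma \ref{band} to each remaining layer. It gives a number $\bar c$ with
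$|\bar c-c_i|\lesssim\sqrt N\,r^*$, because $|c(\alpha^*)-c_i|\le r^*$. By
\eqref{basic} and \eqref{growth}, the sum of $|\bar c-c_i|/\rho$ over all arches
that use the same $\alpha^*$ is $O(N^{3/2}N^{-3}N^{1/2})=O(1)$. There are $O(n)$
choices of $\alpha^*$ in all. The terms $q^{2/3}$ sum to $O(n)$ by
\eqref{gapsum}. So it suffices to show that the layers of level $i$ have
$O(n)$ significant spokes in total.

\emph{Significant spokes.} In a remaining marked layer all walls have radii
in $[R,NR]$. Hence they satisfy $R/\sqrt N\lesssim a_j\lesssim N^{2.5}R$, where
the upper bound follows from the lower bound and $\rho\le Kw$. By Lemma
\ref{pocket}(a), all spokes of its band have length $O(N^3R)$. A significant
spoke has, at some wall,
\begin{equation}\label{sig}
N^{-0.9}R\lesssim f\lesssim N^{2.5}R .
\end{equation}

Fix a mark and one of its sectors, of angle $\theta$. List, by increasing
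order, the chains of level $i$ in which they give a significant spoke. In each
chain this happens for $O(1)$ layers. By Lemma \ref{gaps} and (2), consecutive
orders $N<N'$ in the list satisfy $N\le(N')^{0.6}$. So only $O(1)$ chains in
the list have $N^{-5}<\theta<N^{-0.1}$.

At most one chain in the list has $\theta\le N^{-5}$. To see this, let $f_0$ be
the length of the rim if the mark is central, and $0$ otherwise. For such a
chain $|f-f_0|\lesssim\theta N^3R$, so \eqref{sig} gives $R/N\le f_0\le N^3R$.
Suppose a later chain also has this property, with parameters $N',R'$. Its
band contains the entire earlier chain, so
$$
R\exp(\Omega(N^{0.2}))\le N'R'\le(N')^2f_0\le(N')^2N^3R .
$$
As $M_1$ is large, this gives $\log_2N'\ge N^{0.1}$. So $N'\ge M_{i+1}$, a
contradiction.

Finally, consider a chain with $\theta\ge N^{-0.1}$ that is not last in the
list. The leg carrying the spoke meets an arch of a later chain, so it
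crosses the layer discarded in (3). That layer has more than $40$ arches, with
widths between $N^{-0.6}R$ and $NR$. Fix three of them whose widths are within
a factor $N^{0.1}$, and let $w$ be the width of the middle one. The leg crosses
all three in order. So the middle arch has a step in our sector at which both
walls have radius at least $N^{-0.1}w$. For that arch
$\sum\theta^2R^-R^+\le\rho w\le Kw^2$. Thus only $O(N^{0.4})$ sectors arise in
this way for a given chain, and $O(n)$ for all chains together. All other
cases contribute $O(1)$ per mark.
\end{proof}

The arches not discarded are called {\bf retained}. Put $c_{-1}=c$. For a
retained arch put $e_i=|c_i-c_{i-1}|$ if its level is at least $i$, and
$e_i=0$ otherwise. Since $\rho\le Kw$, Lemma \ref{ci} gives
\begin{equation}\label{ei}
\sum_\alpha e_i(\alpha)/w(\alpha)\lesssim n\qquad\text{for every }i.
\end{equation}

We also need to compare $c_i$ on nearby arches of different pieces. Put
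$D=C_2\sqrt{M_{i+1}}$, where $C_2$ is a large constant depending only on the
constants in \eqref{basic}. Two retained arches of level greater than $i$ are
{\bf $i$-close} if they are in the same chain, have the same width $w$, both
satisfy $|c-c_i|\le w$, and have feet whose midpoints are within $Dw$. The
{\bf jump} $d_i(\alpha)$ is the maximum of $|c_i(\alpha)-c_i(\alpha')|$ over
the arches $\alpha'$ that are $i$-close to $\alpha$, or $0$ if there are none.

\begin{lemma}\label{jumps}
$\sum_i\sum_\alpha\min(1,d_i(\alpha)/w(\alpha))\lesssim n$.
\end{lemma}

\begin{proof}
For $i$-close arches, the distance between the left feet and the distance
between the right feet are comparable by Lemma \ref{compare}, and the smaller
is at most $Dw$. So their radii and their centers differ by at most $D'w$,
where $D'\simeq D$. In particular $d_i\lesssim Dw$.

Represent the arches of a chain by the disjoint intervals $(r,r+w)$, and a
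piece by the smallest interval containing its arches. For a given piece,
only $O(D\log D)$ arches are such that the piece lies within $D'w$ of $r$ and
has length in $[w,D'w]$. We bound the terms for these arches by $1$.

For any other arch with nonzero jump, the two pieces involved are both longer
than the distance between them. So the longer one is the nearest piece, on
that side of the shorter one, that is at least as long. There are therefore
at most twice as many such pairs as pieces. For a fixed pair the jump is a
fixed number $d$. The arches concerned have $w\gtrsim d/D$, and there are $O(D)$
of them for each dyadic value of $w$. So they contribute $O(D\log D)$.

The sum for a given $i$ is thus $O(nD\log D/M_{i+1})$, and this is summable
in $i$.
\end{proof}

\section{Patterns}\label{patterns}

Put $\epsilon=1/100$. A {\bf pattern} of level $i$ is a sequence
$\alpha_0,\dots,\alpha_m$, $m\ge1$, of consecutive retained arches of a tube,
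such that $\alpha_0$ and $\alpha_m$ have level $i$, the {\bf interior} arches
$\alpha_1,\dots,\alpha_{m-1}$ have greater level, and
$\sum_t|c(\alpha_t)-c_i(\alpha_t)|\le2w$. In a ring the arches are read
cyclically, and $\alpha_m=\alpha_0$ is allowed. We orient each pattern so that
the order of $\alpha_0$ is at most that of $\alpha_m$, and call the former the
order of the pattern. Its {\bf axis} and {\bf defect} are defined by
$$
\xi_1=c_i(\alpha_0),\qquad \xi_{t+1}=2c_i(\alpha_t)-\xi_t\quad(1\le t<m),
\qquad \Delta=|\xi_m-c_i(\alpha_m)| .
$$
The defect does not depend on the orientation. The distance between the tube
and the axis changes by $O(w)$ along the pattern. So by \eqref{basic},
\begin{equation}\label{defect}
\Delta\lesssim\sqrt{M_{i+1}}\,w .
\end{equation}

\begin{lemma}\label{classes}
The patterns of level $i$ and order $N$ fall into $O(n/N)$ classes such that
patterns in one class have different first arches and pass through the same
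sequence of $i$-pieces.
\end{lemma}

\begin{proof}
Consider the $i$-pieces of order at least $N$. The band of each meets one side
of $e$ in two intervals. Let $Z\subset e$ be the set of their $O(n/N)$
endpoints. For each pattern, choose a point outside $Z$ in the common part of
the feet of each two consecutive arches. Call it a crossing, and give it the
direction of the pattern.

An arch at a crossing belongs to the piece of least order that has an interval
containing the crossing on that side of $e$. Hence the direction of a crossing
and its component of $e\setminus Z$ determine its incoming and outgoing pieces.
In particular they determine whether it is first or last in its pattern. Call
two crossings neighbors if they have the same component and direction, and no
other crossing with that direction lies between them. The first crossings
form $O(n/N)$ sequences of successive neighbors.

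Follow two neighbors that are not last through their next arches. These belong
to one piece of level greater than $i$, and no other crossing coming from that
piece lies between the two new crossings. So the new crossings are neighbors
unless a point of $Z$ separates them. The bands of such pieces are disjoint, so
each point of $Z$ separates at most two pairs in this way. Thus all but
$O(n/N)$ pairs of neighboring first crossings stay neighbors to the end. Cut
the sequences at the exceptional pairs.
\end{proof}

List the patterns of a class by increasing radius of $\alpha_0$. Let
$Q=\lceil C_3\sqrt N\log M_{i+1}\rceil$, with $C_3$ a large constant, and call
all but the first $Q$ patterns {\bf regular}. Since
$\log M_{i+1}\lesssim N^{0.1}$, there are $O(n)$ patterns in all that are not
regular.

Compare a regular pattern with the one $Q$ places earlier, and let $w'$ be the
width of the earlier one. By \eqref{growth} and \eqref{basic}, the ratio
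$\rho(\alpha_0)/(M_{i+1}w')$ is as large as we like if $C_3$ is large. The two
patterns have the same defect. Applying \eqref{defect} to the earlier one, we
conclude that every regular pattern satisfies
\begin{equation}\label{regular}
\Delta\le\epsilon\rho(\alpha_0)/K\le\epsilon w,\qquad w\ge M_{i+1}w' .
\end{equation}

Let $\mathcal I_h$ be the set of arches interior to regular patterns of level
$h$. For $k>h$ the function $e_k$ is constant on $h$-pieces. Each arch is
interior to at most one pattern of level $h$. So comparing each regular
pattern with the one $Q$ places earlier, \eqref{regular} and \eqref{ei} give
\begin{equation}\label{interior}
\sum_{\alpha\in\mathcal I_h}\frac{e_k(\alpha)}{w(\alpha)}
\lesssim\frac n{M_{h+1}}\qquad(h<k).
\end{equation}

We now declare certain arches to be {\bf breaks}. These include all discarded
arches, and the first arch of each pattern that is not regular. In addition,
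we go along each tube and make an arch a break whenever the sum of
$\sum_id_i$ since the last break exceeds $\epsilon w$. By Lemma \ref{jumps},
there are $O(n)$ breaks in all.

\begin{lemma}\label{rings}
For each $i$, there are $O(n)$ rings that have no break and whose least level
is $i$.
\end{lemma}

\begin{proof}
The composition of the reflections in the centers $c(\alpha)$ around such a
ring is a translation of length $s$. Suppose $\sum|c-c_i|\le s/8$ on the ring.
Then the reflections in the points $c_i(\alpha)$ compose to a translation of
length at least $3s/4$. On the other hand, the arches of level $i$ divide the
ring into regular patterns. Following their axes, we see that this translation
has length at most the sum of their defects. Each arch is first in at most two
patterns, so by \eqref{regular} this sum is at most $2\epsilon s$. This is a
contradiction.

Hence $\sum|c-c_i|>s/8$. Every arch of the ring has $\rho\le Ks$, so the ring
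contributes at least $1/(8K)$ to the sum in Lemma \ref{ci}.
\end{proof}

\section{Proof of Theorem \ref{count}: the doubling argument}\label{doubling}

Remove the last arch of each ring, so that all the tubes become strips. A
{\bf run} $X$ is a sequence of consecutive cross-sections of a tube on $e$,
together with the arches between them, none of which is a break. Let $|X|\ge1$
be its number of cross-sections. Their midpoints are at least $w$ apart. Call
$X$ {\bf $i$-accurate} if all its arches have level at least $i$ and
$\sum_X|c-c_i|\le2\epsilon w$.

\begin{lemma}\label{mirror}
An $i$-accurate run contains at most two arches of level $i$. If it contains
two, and they cut it into the runs $X_0,X_1,X_2$ in this order, then
$|X_0|+|X_2|\le|X_1|$.
\end{lemma}

\begin{proof}
We prove the second statement first. The two arches and $X_1$ form a regular
pattern $\alpha_0,\dots,\alpha_m$, where $m=|X_1|$. By symmetry we may assume
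that $\alpha_0$ follows $X_0$. Let $x_1,\dots,x_m$ be the midpoints of the
cross-sections of $X_1$. Let $z_1,z_2,\dots$ be those of $X_0$, read backwards
from $\alpha_0$. We claim that
\begin{equation}\label{reflect}
|x_t+z_t-2\xi_t|\le6\epsilon w\qquad\text{for }t\le\min(m,|X_0|).
\end{equation}

For $t=1$ the left side is $2|c(\alpha_0)-c_i(\alpha_0)|$. Suppose
\eqref{reflect} holds for $t$. By \eqref{basic},
$|x_t-\xi_t|\lesssim\sqrt{M_{i+1}}\,w$, so $|x_t-z_t|\le Dw$ by the choice of
$C_2$. The arch $\alpha_t$ from $x_t$ to $x_{t+1}$ and the arch $\alpha'$ from
$z_t$ to $z_{t+1}$ are on the same side of $e$, and both have level greater
than $i$. Take the one with the smaller order $N\ge M_{i+1}$. Since it is
retained, the outermost arch of its chain has width at least
$\exp(\Omega(N^{0.2}))\,w>(D+1)w$. That arch therefore encloses both $\alpha_t$
and $\alpha'$. So they are in the same chain and are $i$-close. Consequently,
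from $t$ to $t+1$ the left side of \eqref{reflect} increases by at most
$$
2|c(\alpha_t)-c_i(\alpha_t)|+2|c(\alpha')-c_i(\alpha')|+2d_i(\alpha_t).
$$
The initial value and all these increments sum to at most
$4\epsilon w+2\epsilon w$. This proves \eqref{reflect}.

Let $y_m,y_{m-1},\dots$ be the midpoints for $X_2$, read forwards from
$\alpha_m$. Since $\Delta\le\epsilon w$, the same argument gives
$|x_t+y_t-2\xi_t|\le8\epsilon w$ whenever $t\ge1$ and $y_t$ exists. If $y_t$ and
$z_t$ both existed for some $t\in[1,m]$, they would be less than $w$ apart,
which is impossible. Hence $|X_0|+|X_2|\le m$.

Three successive arches of level $i$ would give nonempty runs with
$|X_0|+|X_2|\le|X_1|$ and $|X_1|+|X_3|\le|X_2|$. This is also impossible.
\end{proof}

Call a run {\bf $i$-admissible} if all its arches have level at least $i$ and
$\sum_Xe_h\le\epsilon w/(h+1)^2$ for $0\le h<i$. Every run is $0$-admissible.
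Let $\mu(X)$ be the least level of an arch in $X$, or $L$ if there is no arch.
Let $\nu_{i,k}(\alpha)$ be the number of $h\in[i,k)$ with
$\alpha\in\mathcal I_h$.

\begin{lemma}\label{length}
If $X$ is $i$-admissible, then
$$
|X|\le2^{L-\mu(X)}+\sum_{k=i}^{L-1}\sum_{\alpha\in X}
2^{L-k+\nu_{i,k}(\alpha)}\,\frac{(k+1)^2e_k(\alpha)}{\epsilon w}.
$$
\end{lemma}

\begin{proof}
We use downward induction on $i$. For $i=L$ we have $|X|=1$. For $i<L$, by
removing $b\le(i+1)^2\sum_Xe_i/(\epsilon w)$ arches we can cut $X$ into $b+1$
runs $Y$ with $\sum_Ye_i\le\epsilon w/(i+1)^2$. These runs are $i$-accurate.

It suffices to bound each $|Y|$ by $2^{L-\mu(Y)}$ plus the terms of the double
sum with $k>i$ and $\alpha\in Y$. Indeed, the $b$ extra leading terms are each
at most $2^{L-i}$, so they are covered by the terms with $k=i$.

If $Y$ has no arch of level $i$, it is $(i+1)$-admissible and the induction
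hypothesis applies. If it has one, apply the induction hypothesis to the two
runs on either side of that arch. If it has two, then $|Y|\le2|X_1|$ by Lemma
\ref{mirror}, where $X_1$ is the run between them. Apply the induction
hypothesis to $X_1$. All its arches are in $\mathcal I_i$, so
$\nu_{i,k}=\nu_{i+1,k}+1$ for them, which accounts for the factor $2$.
\end{proof}

We can now finish. Since
$2^{\nu_{0,k}(\alpha)}\le1+\sum_{h<k,\ \alpha\in\mathcal I_h}2^{h+1}$, the
estimates \eqref{ei} and \eqref{interior} give
$$
\sum_\alpha2^{\nu_{0,k}(\alpha)}\frac{e_k(\alpha)}{w(\alpha)}
\lesssim n+\sum_h\frac{2^{h+1}n}{M_{h+1}}\lesssim n .
$$
Apply Lemma \ref{length} with $i=0$ to all maximal runs. The double sums
contribute $O(\sum_k2^{L-k}(k+1)^2n)=O(2^Ln)$. The original strips and the rings
with breaks give $O(n+A)$ maximal runs, whose leading terms contribute
$O(2^L(n+A))$. By Lemma \ref{rings}, the leading terms for the other rings
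contribute $O(\sum_i2^{L-i}n)$.

The original family has at most twice as many cross-sections on $e$ as these
runs do. Since $L\le\log^*n+O(1)$, this proves Theorem \ref{count}, and with it
Theorem \ref{upper}.

\end{document}
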